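\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential decay of correlations]{Exponential decay of correlations is ubiquitous under quasi-periodic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed connected manifold of dimension at least two, in particular every closed surface, carries real-analytic, quasi-periodically forced, volume preserving diffeomorphisms with exponential decay of correlations along the fibers. The forcing can be uniformly small and can be added to any given map. Two frequencies suffice in the analytic class, and one in the class $C^\infty$. In the class $C^r$ with more than $2r$ frequencies, almost every system has exponential decay. These systems also have a positive Lyapunov exponent, satisfy the Central Limit Theorem, and obey large deviation bounds of every polynomial order. The results hold for Hamiltonian systems as well.
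\end{abstract}
\maketitle

\section{Introduction}

The smooth realization problem asks which ergodic properties a volume preserving system can have on a given manifold. For qualitative properties the answer is known in great generality. Bernoulli diffeomorphisms exist on every surface, by Katok \cite{Ka}, and even in the analytic class, by Gerber \cite{Ge}. They exist in higher dimensions by Brin, Feldman and Katok \cite{BFK}, and Dolgopyat and Pesin \cite{DP} showed that all their Lyapunov exponents can be made non-zero. Pesin, Senti and Shahidi \cite{PSS} asked whether one can also have exponential or polynomial decay of correlations, the Central Limit Theorem and large deviation bounds. They obtained these properties, with a polynomial rate and in the class $C^{1+\beta}$, on every closed oriented surface.

The surface examples have two limitations. Their neutral fixed points rule out an exponential rate, and they are special constructions that say little about typical systems. We know of no $C^\infty$ area preserving diffeomorphism with exponential decay on the sphere, or in the isotopy class of the identity on any surface. There is a Lipschitz example on the two-torus \cite{ELM}, and a smooth flow on the three-torus \cite{JZ}. The standard map with a large parameter is now known to have positive entropy \cite{OA,Sl}, but it has elliptic islands for a dense set of large parameters \cite{Du}.

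The situation is different if the system receives fresh randomness at all times. Exponential mixing is then known for many models \cite{DKK,BBP,BCG,DD}, including flows on the sphere \cite{DN}. Dolgopyat, Fayad and Okunev \cite{DFO} repeat a finite random sequence of surface maps periodically and obtain stochastic behavior over long time intervals. The proofs of exponential mixing for all times rely on a forcing of positive entropy.

In this paper we show that a rotation of a torus is enough as a forcing, and that both limitations then disappear. Any volume preserving map acquires exponential decay of correlations under a suitable small quasi-periodic modulation. The modulation can be real-analytic with two frequencies, or $C^\infty$ with one. In the class $C^r$ with more than $2r$ frequencies, \emph{almost every} system has exponential decay. This last statement applies in particular near integrable systems, where in high regularity KAM theory gives invariant tori. As far as we know, these are the first smooth systems on the sphere that mix exponentially under a forcing of zero entropy. We do not settle the problem without forcing. The existence of a single $C^\infty$ area preserving diffeomorphism of the sphere with exponential decay remains open.

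We choose the forcing function at random, once and for all. Along $n$ steps of a Diophantine rotation its values contain an independent noise of some amplitude $\delta_n$. The amplitude tends to zero, so it cannot give a uniform rate of mixing by itself. We use it to create mixing at one time scale only. At all longer scales we use it to glue two mixing blocks together. For this we introduce a number $Z(G)$ that measures how well a map $G$ mixes at all pairs of spatial scales. It is submultiplicative on average when one random map is inserted between two blocks. The loss in $\log Z$ is of order $\log(n/\delta_n)$, which is negligible against the length $n$.

Several ideas come from earlier work. The passage from the two-point motion to almost sure mixing goes back to \cite{DKK}. Exact rates in negative Sobolev norms for scale invariant noise are found in \cite{CDG}. Ledrappier and Young \cite{LY} used a small noise to prevent cancellation between blocks of matrices. Choosing a quasi-periodic potential at random, scale by scale, is a known device for Schr\"odinger operators \cite{Ch,Chu}. The functional $Z$ and its gluing inequality appear to be new.

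Section 2 contains definitions and Section 3 the results. In Section 4 we study the forcing. Section 5 treats the two-point motion, and Section 6 the functional $Z$. In Section 7 we bound the measure of the phases at which $Z$ is large, and in Section 8 we finish the proofs.

\section{Definitions and notations}

Let $M$ be a closed connected smooth manifold of dimension $d\ge2$ with a smooth probability volume $m$. Fix a Riemannian metric whose volume is $m$. We write $C^\varrho$, $0<\varrho\le1$, for the H\"older functions, $L^2_0$ for the square integrable functions of zero mean, and $\|\cdot\|$ for the $L^2$ norm. The Haar measure of $B\subset\T^k=\R^k/\Z^k$ is $|B|$. A sequence \emph{decays rapidly} if it is $O(n^{-P})$ for every $P$.

\subsection{Frequencies}
A vector $\alpha\in\R^k$ is \emph{of class} $\tau>0$ if for some $c,A>0$,
\[
\dist(n\alpha,\Z^k)\ge c\,n^{-1/\tau}\quad(n\ge1),\qquad
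\dist(\nu\cdot\alpha,\Z)\ge c\,|\nu|^{-A}\quad(\nu\in\Z^k\setminus\{0\}).
\]
Almost every $\alpha$ is of class $\tau$ for all $\tau<k$.

\subsection{Cocycles}
A \emph{cocycle} is a family $g=(g_\theta)_{\theta\in\T^k}$ of $C^2$ diffeomorphisms of $M$ that preserve $m$, are bounded in $C^2$, and depend H\"older continuously on $\theta$ in the uniform metric. Its iterates are
\[
g^n_\theta=g_{\theta+(n-1)\alpha}\circ\dots\circ g_{\theta+\alpha}\circ g_\theta .
\]
They describe the diffeomorphism or homeomorphism $(\theta,x)\mapsto(\theta+\alpha,g_\theta x)$ of $\T^k\times M$. This skew product has the rotation as a factor, so all statistical properties below refer to the fibers.

\subsection{Decay of correlations}
Set
\[
\Cor^\theta_n(h_1,h_2)=\int (h_1\circ g^n_\theta)\,h_2\,dm-\int h_1\,dm\int h_2\,dm .
\]
The cocycle has \emph{exponential decay of correlations} if for each $\varrho$ there are $\gamma_\varrho>0$ and an almost everywhere finite function $C(\theta)$ such that, for all $h_1,h_2\in C^\varrho$ and $n\ge0$,
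\[
|\Cor^\theta_n(h_1,h_2)|\le C(\theta)\,e^{-\gamma_\varrho n}\|h_1\|_{C^\varrho}\|h_2\|_{C^\varrho}.
\]

\subsection{Birkhoff sums and Lyapunov exponents}
We write $B^\theta_nh=\sum_{j=0}^{n-1}h\circ g^j_\theta$ and regard this sum as a random variable on $(M,m)$. The \emph{top Lyapunov exponent} is $\lim\frac1n\log\|Dg^n_\theta(x)\|$. It exists for almost every $(\theta,x)$.

\section{Main Results}

Call smooth divergence-free vector fields $X_1,\dots,X_p$ \emph{ample} if:
\begin{enumerate}
\item[(A1)] for $x\ne y$, the vectors $(X_i(x),X_i(y))$ span $T_xM\times T_yM$;
\item[(A2)] at every non-zero $v\in TM$, the natural lifts of the $X_i$ to $TM$ span $T_v(TM)$.
\end{enumerate}
Such families always exist, see Lemma \ref{ample}. Let $\Phi_i^t$ be the flow of $X_i$, and for $b\in\R^p$ put
\[
R_b=\Phi_1^{b_1}\circ\dots\circ\Phi_p^{b_p}.
\]
Let $a\colon\T^k\to\R^p$ be a random function whose coordinates are independent centered Gaussian fields with covariance $\sum_{\nu\in\Z^k}\sigma_\nu e^{2\pi i\nu\cdot(\theta-\theta')}$. Given a cocycle $f$ and $\eps>0$, define
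\begin{equation}\label{model}
g_\theta=f_\theta\circ R_{b(\theta)},\qquad b(\theta)=\eps\tanh a(\theta),
\end{equation}
where $\tanh$ acts on each coordinate. The function $a$ is drawn once. After that, $g$ is a deterministic quasi-periodic system. We consider two spectra, polynomial and Gevrey, with a parameter $\beta>0$:
\begin{enumerate}
\item[(P)] $\sigma_\nu=(1+|\nu|)^{-k-2\beta}$, where $2\beta<\tau$;
\item[(G)] $\sigma_\nu=L^{-k}\exp\bigl(-(|\nu|/L)^\beta\bigr)$, where $\beta<\tau$ and $L\ge1$.
\end{enumerate}

\begin{thm}\label{main}
Let $X_1,\dots,X_p$ be ample and let $\eps>0$ be sufficiently small. Let $\alpha$ be of class $\tau$, and let $f$ be any cocycle. The cocycle \eqref{model} has the following properties almost surely in case {\rm(P)}, and with probability tending to one as $L\to\infty$ in case {\rm(G)}.
\begin{enumerate}
\item It has exponential decay of correlations. Moreover, $\int|\Cor^\theta_n(h_1,h_2)|\,d\theta$ decays rapidly for all $h_1,h_2\in C^\varrho$.
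\item Its top Lyapunov exponent is positive almost everywhere. If $d=2$, both exponents are therefore non-zero.
\item For each $h\in C^\varrho$ of zero mean and almost every $\theta$, the sums $n^{-1/2}B_n^\theta h$ converge in law to the centered normal distribution with variance
\[
\sigma^2(h)=\int h^2\,dm+2\sum_{n\ge1}\int\Cor_n^\theta(h,h)\,d\theta\ \ge0 .
\]
\item For each such $h$, almost every $\theta$ and every $t>0$, the measure $m(|B^\theta_nh|>tn)$ decays rapidly.
\end{enumerate}
\end{thm}

Case (G) gives realization in high regularity. Here the unforced map is arbitrary, and may be the identity.

\begin{cor}\label{exist}
Let $f$ be a $C^\infty$ diffeomorphism of $M$ preserving $m$, and let $\mathcal U$ be a $C^\infty$ neighborhood of $f$.
\begin{enumerate}
\item For almost every $\alpha\in\R$ there is a $C^\infty$ cocycle over $\T^1$ with values in $\mathcal U$ and with properties {\rm(1)--(4)}.
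\item If $M$, $m$ and $f$ are real-analytic, then for almost every $\alpha\in\R^2$ there is a real-analytic cocycle over $\T^2$ with values in $\mathcal U$ and with properties {\rm(1)--(4)}.
\item Every $C^\infty$ divergence-free vector field of period one in time is a limit, uniformly with all derivatives on $\R\times M$, of $C^\infty$ divergence-free fields that are quasi-periodic with two frequencies and whose flows have exponential decay of correlations.
\end{enumerate}
If $m$ is the volume of a symplectic form, analytic in part {\rm(2)}, the perturbations can be chosen Hamiltonian.
\end{cor}

Case (P) shows that exponential decay is typical. The cocycles that are $C^r$ in $(\theta,x)$ form a group under composition at each $\theta$. Following \cite{HSY}, call a subset \emph{prevalent} if there is a probability measure on this group such that, for every cocycle $f$, the cocycle $(f_\theta\circ h_\theta)$ lies in the subset for almost every $h$.

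\begin{cor}\label{prev}
Let $2\le r<k/2$. For almost every $\alpha\in\R^k$, the cocycles with properties {\rm(1)--(4)} are prevalent and dense among the $C^r$ cocycles over $\T^k$. The same holds among symplectic cocycles.
\end{cor}

A bound on $r$ in terms of $k$ is to be expected here, since invariant tori survive small quasi-periodic forcing of high regularity \cite{JS}. We do not claim that $k/2$ is optimal.

\section{The forcing}

Constants $c,C>0$ may change from line to line. Unless stated otherwise they depend only on $M$, the $X_i$, $\eps$, $\alpha$, $\tau$, $\beta$ and $f$. In particular they do not depend on $L$. Note that $\sum\sigma_\nu\le C$ in both cases. Almost surely, $a$ is $C^r$ for all $r<\beta$ in case (P). In case (G) it is $C^\infty$, and real-analytic if $\beta\ge1$; see \cite{Kah}. So $g$ is almost surely a cocycle.

\subsection{Ample families}

\begin{lem}\label{ample}
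Ample families exist. They can be chosen Hamiltonian in the symplectic case, and real-analytic in the analytic case.
\end{lem}
\begin{proof}
Compactify the set of pairs $x\ne y$ by adding the unit tangent bundle. For $y$ near $x$, condition (A1) says in a chart that the vectors
\[
\Bigl(X_i(x),\frac{X_i(y)-X_i(x)}{|y-x|}\Bigr)
\]
span $\R^{2d}$. These vectors extend continuously to the added points, where the condition becomes (A2). Thus ampleness is a rank condition on a compact space. It is $C^1$ open, and it suffices to arrange it at one point at a time.

In a volume preserving chart, or a Darboux chart, use the affine divergence-free or Hamiltonian fields. They suffice because $\mathfrak{sl}(d)v=\mathfrak{sp}(d)v=\R^d$ for $v\ne0$. Extend them to $M$ by cutting off their potentials, with disjoint supports in the case of two distinct points. For the last assertion, approximate the potentials by analytic ones \cite{Gr}.
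\end{proof}

\subsection{The independent part of the forcing}

\begin{lem}\label{noise}
There are $c,C_\alpha>0$ with the following property. Suppose that $N\ge C_\alpha n^{1/\tau}$ and $0<\delta^2\le cN^k\min_{|\nu|\le N}\sigma_\nu$. Then for each $\theta$,
\[
\bigl(a(\theta+j\alpha)\bigr)_{0\le j<n}\quad\text{has the law of}\quad(\bar a_j+\delta\xi_j)_{0\le j<n}.
\]
Here the $\xi_j$ are independent standard Gaussian vectors, and $(\bar a_j)$ is a centered Gaussian sequence, independent of them, whose variances are at most $C$.
\end{lem}
\begin{proof}
It suffices to show that the covariance matrix of one coordinate is at least $\delta^2I$. Take a smooth even function $0\le\chi\le1$, supported in the unit ball of $\R^k$ and equal to one near zero. Put $F(\theta)=\sum_\nu\chi(\nu/N)e^{2\pi i\nu\cdot\theta}$. The covariance matrix dominates $\min_{|\nu|\le N}\sigma_\nu$ times the matrix $\bigl(F((i-j)\alpha)\bigr)_{i,j}$.

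We have $F(0)\ge cN^k$, and Poisson summation gives $|F(\theta)|\le CN^k(N\dist(\theta,\Z^k))^{-k-1}$. The points $j\alpha$, $0\le j<n$, are $s$-separated with $s=cn^{-1/\tau}$. So the off-diagonal entries of a row have absolute sum at most $CN^k(Ns)^{-k-1}$. This is less than $F(0)/2$ when $C_\alpha$ is large.
\end{proof}

We introduce an initial time scale $n_0$. In case (P) it is an arbitrary large power of two. In case (G) it is the largest power of two with $C_\alpha n_0^{1/\tau}\le L$, so that $n_0\to\infty$ with $L$. Take $N=C_\alpha n^{1/\tau}$ in the first case and $N=L\max(1,(n/n_0)^{1/\tau})$ in the second. Lemma \ref{noise} then applies with $\delta=\delta_n\le1$, where
\[
\delta_n=c\,n^{-\beta/\tau}\ \text{ in case (P)},\qquad
\delta_n=c\exp\bigl(-\tfrac12(n/n_0)^{\beta/\tau}\bigr)\ \text{ in case (G)}.
\]
Put $\kappa(n)=\log(2n/\delta_n)$. The restrictions on $\beta$ enter only through the following two facts. For some $0<\eta<1/10$,
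\begin{equation}\label{k1}
\kappa(n)\le Cn^{1-4\eta},
\end{equation}
and
\begin{equation}\label{k2}
\frac1{\delta_{n_0}^{2}}\sum_{j\ge0}\frac{\kappa(2^jn_0)}{2^jn_0}\longrightarrow0\qquad\text{as }n_0\to\infty .
\end{equation}
Indeed, the sum is $O(\log n_0/n_0)$ in both cases.

Let $Q=[-\eps,\eps]^p$. For fixed $\bar a\in\R^p$ and $0<\delta\le1$, a change of variables shows that the law of $\eps\tanh(\bar a+\delta\xi)$ has on $Q$ a density bounded by
\begin{equation}\label{dens}
C\delta^{-p}e^{2|\bar a|_1},
\end{equation}
where $|\cdot|_1$ is the sum of the absolute values of the coordinates.

\section{Proof of Theorem \ref{main}: Technical Lemmas}

For a volume preserving map $G$ put $U_G\phi=\phi\circ G^{-1}$, and let $T_G=U_{G\times G}$ act on $L^2(M\times M)$. We abbreviate $T_{R_b}$ to $T_b$.

To a pair with $\dist(x,y)\asymp2^{-l}$ and $l$ large we assign the \emph{rescaled coordinate} $u=2^l\exp_x^{-1}y\in TM$. In this coordinate the map $(b,x,y)\mapsto(R_bx,R_by)$ converges in $C^\infty$, as $l\to\infty$, to $(b,u)\mapsto DR_bu$. By (A1) and (A2) its derivative in $b$ is onto at $b=0$, uniformly in the pair. No rescaling is needed for pairs far from the diagonal. We take $\eps\le1/2$ so small that this uniform surjectivity persists for $b\in2Q$. Pushing measures forward by a submersion gives two facts.
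\begin{enumerate}
\item[(S1)] The image of Lebesgue measure on $Q$ under $b\mapsto(R_bx,R_by)$ has density at least $c2^{dl}$ at all pairs whose rescaled coordinate is within $c$ of that of $(x,y)$.
\item[(S2)] The image of a fixed smooth density supported in $2Q$ has a density $K(x,y;x',y')$ that is smooth for $x\ne y$. It vanishes unless $\dist(x',y')\asymp\dist(x,y)$. Its derivatives of order $j\ge0$ in the four variables are $O(\dist(x,y)^{-d-j})$.
\end{enumerate}

\begin{lem}\label{poin}
For $F\in L^2_0(M\times M)$ we have $\|F\|\le C\sup_{b\in Q}\|T_bF-F\|$.
\end{lem}
\begin{proof}
Fix a large $l_0$. Put $A_{l_0}=\{\dist(x,y)>2^{-l_0-1}\}$ and $A_l=\{2^{-l-1}<\dist(x,y)<2^{-l+1}\}$ for $l>l_0$. Let $F_l$ be the mean of $F$ on $A_l$, and set
\[
\mathcal E_l=\int_{A_l}\int_Q|F(R_bx,R_by)-F(x,y)|^2\,db\,dm\,dm .
\]
Then $\sum_l\mathcal E_l\le C\sup_b\|T_bF-F\|^2$.

For $l>l_0$, the rescaled coordinate identifies $A_l$ with the fixed domain $\{\frac12<|u|<2\}\subset TM$. This domain and $A_{l_0}$ are connected, because $d\ge2$. Cover them by finitely many small balls. By (S1), $\mathcal E_l$ controls the mean square oscillation of $F$ on each ball. Chaining overlapping balls gives $\int_{A_l}|F-F_l|^2\le C\mathcal E_l$.

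The set $A_l\cap A_{l+1}$ has measure comparable to $2^{-dl}$. Hence $2^{-dl}|F_{l+1}-F_l|^2\le C(\mathcal E_l+\mathcal E_{l+1})$. Also
\[
2^{-dl/2}|F_l-F_{l_0}|\le\sum_{l_0\le i<l}2^{-d(l-i)/2}\cdot2^{-di/2}|F_{i+1}-F_i| .
\]
Young's convolution inequality yields $\sum_l2^{-dl}|F_l-F_{l_0}|^2\le C\sum_l\mathcal E_l$. Therefore $\|F\|^2\le\|F-F_{l_0}\|^2\le C\sum_l\mathcal E_l$.
\end{proof}

\begin{lem}\label{gap}
For each $A$ there is $0<c_A\le1$ such that, if $|\bar a|_1\le A$, $0<\delta\le1$ and $b=\eps\tanh(\bar a+\delta\xi)$, then $\E T_b$ has norm at most $e^{-c_A\delta^2}$ on $L^2_0(M\times M)$.
\end{lem}
\begin{proof}
Write $T_b=V_1^{b_1}\cdots V_p^{b_p}$, where $V_i^t=T_{\Phi_i^t}$ are unitary groups. Put $F_i=V_{i+1}^{b_{i+1}}\cdots V_p^{b_p}F$ and $e_i=\sup_{|t|\le1}\|V_i^tF_i-F_i\|$. Telescoping gives $\|T_{b'}F-T_bF\|\le\sum_ie_i$ for every $b'\in Q$, including $b'=0$. By Lemma \ref{poin},
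\begin{equation}\label{ei}
\|F\|^2\le C\sum_ie_i^2\qquad\text{for every value of }b.
\end{equation}

The coordinates $b_i$ are independent. The law of $b_i$ dominates a fixed multiple of the uniform law on an interval of length $c\delta$, with constants depending on $A$. So its characteristic function $\varphi_i$ satisfies
\[
1-|\varphi_i(s)|^2\ge c\min(1,\delta^2s^2)\ge c'\delta^2|1-e^{its}|^2\qquad(|t|\le1).
\]
Condition on all coordinates except $b_i$. By the spectral theorem, the conditional variance of $T_bF$ is the integral of $1-|\varphi_i|^2$ against the spectral measure of $F_i$ for the group $V_i^t$. It is therefore at least $c'\delta^2e_i^2$. Thus
\[
\|F\|^2-\|\E T_bF\|^2=\E\|T_bF-\E T_bF\|^2\ge c'\delta^2\,\E e_i^2
\]
for each $i$. Sum over $i$ and use \eqref{ei}.
\end{proof}

Let $\Delta$ be the Laplacian. For $l\ge0$ define the smoothing operator
\[
S_l=(1-4^{-l}\Delta)^{-d}.
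\]

\begin{lem}\label{smooth}
For all real $\phi,\psi\in L^2(M)$,
\[
\int_Q\langle U_{R_b}\phi,\psi\rangle^2\,db\le C\sum_{l\ge0}2^{-dl}\|S_l\phi\|^2\|S_l\psi\|^2 .
\]
\end{lem}
\begin{proof}
Majorize the indicator of $Q$ by a smooth density as in (S2). The left side is then at most
\[
\int\phi(x)\phi(y)K(x,y;x',y')\psi(x')\psi(y').
\]
Use a dyadic partition of unity in $\dist(x,y)$ to write $K=\sum_{l\ge0}K_l$. On the support of $K_l$ both $\dist(x,y)$ and $\dist(x',y')$ are at most $C2^{-l}$, and the derivatives of $K_l$ of order $j$ are $O(2^{(d+j)l})$.

In the $l$-th term write $\phi=S_l^{-1}S_l\phi$ and $\psi=S_l^{-1}S_l\psi$. Move the four differential operators $S_l^{-1}$ onto $K_l$. The new kernel has no larger support and is still $O(2^{dl})$. Since
\[
\iint_{\dist(x,y)\le C2^{-l}}|h(x)h(y)|\le C2^{-dl}\|h\|^2,
\]
the term is at most $C2^{dl}2^{-2dl}\|S_l\phi\|^2\|S_l\psi\|^2$. The same estimate without $S_l$ shows that the sum over $l$ converges absolutely.
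\end{proof}

\section{Proof of Theorem \ref{main}: A functional that measures mixing}

\subsection{Definition and basic properties}
Let $s_l(x,y)$ be the kernel of $S_l^2$. We have
\[
S_l^2=\frac1{(2d-1)!}\int_0^\infty t^{2d-1}e^{-t}e^{t4^{-l}\Delta}\,dt .
\]
The standard bounds for the heat kernel and its gradient \cite{LiY} therefore give
\begin{equation}\label{kernel}
c\,2^{dl}\,\mathbf 1_{\{\dist(x,y)\le2^{-l}\}}\le s_l(x,y)\le C2^{dl}\bigl(1+2^l\dist(x,y)\bigr)^{-2d},\qquad|\nabla s_l|\le C2^{(d+1)l}.
\end{equation}
For a volume preserving diffeomorphism $G$, let $H_{ij}(G)$ be the squared Hilbert--Schmidt norm of $S_jU_GS_i$ on $L^2_0(M)$. Computing the trace,
\begin{equation}\label{H}
H_{ij}(G)=\iint s_i(x,y)\,s_j(Gx,Gy)\,dm\,dm-1=\langle T_G(s_i-1),s_j-1\rangle .
\end{equation}
Define
\[
z_{ij}(G)=2^{-d(i+j)/2}H_{ij}(G),\qquad Z(G)=\sup_{i,j\ge0}z_{ij}(G).
\]
Since $H_{ij}\le\min(\tr S_i^2,\tr S_j^2)\le C2^{d\min(i,j)}$,
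\begin{equation}\label{off}
0\le z_{ij}(G)\le C2^{-d|i-j|/2}.
\end{equation}

A \emph{block of length} $n\ge1$ is a composition of at most $2n$ maps, each of the form $f_\theta$ or $R_b$ with $b\in Q$. A block and its inverse have $C^2$ norm at most $e^{Cn}$. The next lemma says that for a block only $O(n^2)$ of the numbers $z_{ij}$ matter.

\begin{lem}\label{finite}
There is $C_1$ such that every block $G$ of length $n$ satisfies
\[
Z(G)\le C\max_{i,j\le C_1n}z_{ij}(G)+Ce^{-n},\qquad\int\|DG\|^{-d}\,dm\le CZ(G).
\]
\end{lem}
\begin{proof}
By Taylor's formula there is $r_0=e^{-Cn}$ such that $\dist(Gx,G\exp_xv)$ is within a factor $2$ of $|DG(x)v|$ whenever $|v|\le r_0$. On $T_xM$ consider the norm $|v|_*=\max(2^i|v|,2^j|DG(x)v|)$, and put
\[
W_{i-j}=2^{d(i+j)/2}\int_M\vol\{v\in T_xM:|v|_*\le1\}\,dm(x).
\]
By homogeneity this depends only on $i-j$.

Choose an integer $i_0$ with $2n\le i_0\le Cn$ and $2^{i_0}\ge r_0^{-2}$, and let $i\ge i_0$. By \eqref{kernel}, the pairs with $\dist(x,y)>r_0$ contribute at most $C2^{-di}r_0^{-2d}\le C$ to the integral in \eqref{H}. For the other pairs, \eqref{kernel} bounds the integrand above by $C2^{d(i+j)}(1+|v|_*)^{-2d}$. It bounds it below by $c2^{d(i+j)}$ on $\{|v|_*\le\frac12\}$. The integral of $(1+|v|_*)^{-2d}$ is a constant times the volume of the unit ball of $|\cdot|_*$. Hence
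\begin{equation}\label{W}
cW_{i-j}-C2^{-di/2}\le z_{ij}\le CW_{i-j}+C2^{-di/2}\qquad(i\ge i_0).
\end{equation}

If $|i-j|>2n$, then $z_{ij}\le Ce^{-n}$ by \eqref{off}. If $|i-j|\le2n$ and $i\ge i_0$, then \eqref{W} gives $z_{ij}\le Cz_{i_0,\,j-i+i_0}+Ce^{-n}$. All remaining pairs have $i,j\le i_0+2n$. This proves the first inequality.

Since $\|DG(x)\|\ge1$, we have $W_0\ge c\int\|DG\|^{-d}\,dm$. Letting $i=j\to\infty$ in \eqref{W} gives the second.
\end{proof}

\subsection{Gluing blocks}

\begin{lem}\label{glue}
If $G_1$ and $G_2$ are blocks whose lengths have sum $n$, then
\begin{equation}\label{g1}
\int_QZ(G_2R_bG_1)\,db\le Cn^3\bigl(Z(G_1)Z(G_2)+e^{-n}\bigr).
\end{equation}
For every volume preserving diffeomorphism $G$ and real $\phi,\psi\in L^2_0(M)$,
\begin{equation}\label{g2}
\int_Q\int_Q\langle U_{R_{b'}GR_b}\phi,\psi\rangle^2\,db\,db'\le CZ(G)\|\phi\|^2\|\psi\|^2 .
\end{equation}
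\end{lem}
\begin{proof}
Let $(e_\mu)$ be a real orthonormal basis of $L^2_0(M)$. Apply Lemma \ref{smooth} to $U_{G_1}S_ie_\mu$ and $U_{G_2}^*S_je_{\mu'}$, and sum over $\mu,\mu'$. This gives
\[
\int_QH_{ij}(G_2R_bG_1)\,db\le C\sum_l2^{-dl}H_{il}(G_1)H_{lj}(G_2),
\]
or equivalently
\[
\int_Qz_{ij}(G_2R_bG_1)\,db\le C\sum_lz_{il}(G_1)z_{lj}(G_2).
\]
Let $i,j\le Cn$. By \eqref{off}, the terms with $l>\max(i,j)+n$ sum to at most $Ce^{-n}$. Each of the other $O(n)$ terms is at most $Z(G_1)Z(G_2)$. The map $G_2R_bG_1$ is a block of length $n+1$, so Lemma \ref{finite} reduces its functional to $O(n^2)$ such pairs $(i,j)$. This proves \eqref{g1}.

For \eqref{g2}, apply Lemma \ref{smooth} in $b'$, and then in $b$ to $\phi$ and $U_G^*S_je_\mu$. As $\|S_l\|\le1$, the left side is at most
\[
C\|\phi\|^2\|\psi\|^2\sum_{i,j}2^{-d(i+j)}H_{ij}(G)\le C\|\phi\|^2\|\psi\|^2Z(G)\sum_{i,j}2^{-d(i+j)/2}.\qedhere
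\]
\end{proof}

Fix a phase $\theta$, and write $f_{(j)}=f_{\theta+j\alpha}$ and $R_{(j)}=R_{b(\theta+j\alpha)}$. For an interval of integers $I=[u,w)$, of length $|I|=w-u$, put
\[
G_I=f_{(w-1)}R_{(w-1)}\cdots f_{(u+1)}R_{(u+1)}f_{(u)},\qquad\zeta(I)=\log\bigl(Z(G_I)+e^{-|I|}\bigr).
\]
The map $R_{(u)}$ is left out on purpose. With this convention $G_{[u,w)}=G_{[v,w)}R_{(v)}G_{[u,v)}$ and $g_\theta^n=G_{[0,n)}R_{(0)}$. We write $\zeta_n(\theta)=\zeta([0,n))$. Then $\zeta([u,u+n))=\zeta_n(\theta+u\alpha)$ and $-n\le\zeta_n\le C$.

\begin{lem}\label{defect}
Let an interval $I$ of length $n$ be divided into consecutive intervals $I_1,\dots,I_q$. Let $D=\zeta(I)-\sum_s\zeta(I_s)$ be the \emph{defect} of this division. Then, for every $\theta$,
\[
\E e^D\le\exp\bigl(Cq\kappa(n)+Cq^2\bigr).
\]
\end{lem}
\begin{proof}
Use Lemma \ref{noise} on $I$. Condition on all $\bar a_j$, and on all $\xi_j$ except those at the $q-1$ division points. This fixes every $\zeta(I_s)$. Now integrate over the division points $v$ one at a time. By \eqref{dens} and \eqref{g1}, each integration replaces $e^{\zeta(J\cup J')}$ by at most $Cn^3\delta_n^{-p}e^{2|\bar a_v|_1}e^{\zeta(J)+\zeta(J')}$, where $J$ and $J'$ are the two intervals meeting at $v$. Finally, H\"older's inequality and the bound on the variances give $\E\exp(2\sum_v|\bar a_v|_1)\le e^{Cq^2}$.
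\end{proof}

\section{Proof of Theorem \ref{main}: An upper bound for the measure of bad phases}

For a given function $a$, put $\bar\zeta_n=\int\zeta_n(\theta)\,d\theta$. We first show that these means decrease linearly.

\begin{prop}\label{mean}
Let $\omega>0$. If $n_0$ is large enough, there is $\gamma>0$ such that, with probability at least $1-3\omega$,
\begin{equation}\label{good}
\bar\zeta_n\le-4\gamma n\qquad\text{for all powers of two }n\ge n_0 .
\end{equation}
\end{prop}
\begin{proof}
\emph{The initial scale.} Let $\delta=\delta_{n_0}$ and fix $\theta$. Apply Lemma \ref{noise} with $n=n_0$. Choose $A$, depending only on $\omega$, so that $|\bar a_j|_1>A$ has probability at most $\omega/4$ for each $j$. With probability at least $1-\omega/2$, at least half of the indices $0<j<n_0$ then satisfy $|\bar a_j|_1\le A$. Condition on such a sequence $(\bar a_j)$.

The maps $R_{(j)}$ are now independent. So $\E T_{G_{[0,n_0)}}$ is a product of unitary operators and of the contractions $\E T_{R_{(j)}}$. By Lemma \ref{gap}, its norm on $L^2_0(M\times M)$ is at most $e^{-c_A\delta^2(n_0-1)/2}$. The function $s_i-1$ has zero mean, and $\|s_i-1\|^2\le\tr S_i^4\le C2^{di}$. Hence \eqref{H} and Lemma \ref{finite} give
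\[
\E\bigl[e^{\zeta_{n_0}(\theta)}\mid(\bar a_j)\bigr]\le Cn_0^2\,e^{-c_A\delta^2(n_0-1)/2}.
\]
By \eqref{k2}, $\delta^2n_0/\log n_0\to\infty$. For large $n_0$, Markov's inequality therefore shows that $\zeta_{n_0}(\theta)>-c_A\delta^2n_0/4$ has probability at most $\omega$. By Fubini's theorem, with probability at least $1-2\omega$ this inequality holds for at most half of the phases. Since $\zeta_{n_0}\le C$, in that event
\[
\bar\zeta_{n_0}/n_0\le-c_A\delta^2/8+C/n_0 .
\]

\emph{The longer scales.} Let $D_n(\theta)$ be the positive part of the defect of dividing $[0,2n)$ into halves. By Jensen's inequality and Lemma \ref{defect}, $\E D_n(\theta)\le C\kappa(2n)$. Since $\bar\zeta_{2n}\le2\bar\zeta_n+\int D_n\,d\theta$, every power of two $n\ge n_0$ satisfies
\[
\frac{\bar\zeta_n}{n}\le\frac{\bar\zeta_{n_0}}{n_0}+\mathcal D,\qquad
\mathcal D=\sum_{j\ge0}\frac1{2^{j+1}n_0}\int D_{2^jn_0}\,d\theta .
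\]
By \eqref{k2}, $\E\mathcal D+C/n_0=o(\delta^2)$ as $n_0\to\infty$. So for large $n_0$ we have $\mathcal D+C/n_0\le c_A\delta^2/16$ with probability at least $1-\omega$. Take $\gamma=c_A\delta^2/64$.
\end{proof}

In case (P) the law of $a$ does not depend on $n_0$, and $\omega$ is arbitrary. So \eqref{good} holds almost surely for some $n_0$ and some $\gamma>0$. In case (G) it holds with probability tending to one as $L\to\infty$. It remains to show that properties (1)--(4) hold almost surely on the event \eqref{good}. From now on $n_0$ and $\gamma$ are fixed.

\begin{prop}\label{tail}
Almost surely on the event \eqref{good}, the measure $|\{\theta:\zeta_n(\theta)>-3\gamma n\}|$ decays rapidly.
\end{prop}
\begin{proof}
Let $c_0>0$ be a small constant, to be chosen below. For large $n$, let $\ell$ be the largest power of two not exceeding $c_0\log n$. Put $q=\lfloor\ell^{2\eta}\rfloor$ and $\ell'=q\ell$. Consider the following divisions of intervals $I\subset[0,n)$:
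\begin{itemize}
\item all divisions into two parts, when $|I|\ge\ell'$;
\item the division into $q$ parts of length $\ell$, when $|I|=\ell'$.
\end{itemize}
Let $\mathcal B_n$ be the set of phases for which one of them has defect larger than $|I|^{1-\eta}$. By \eqref{k1}, the exponent in Lemma \ref{defect} is at most $\frac12|I|^{1-\eta}$ for each of these divisions. Hence
\[
\E|\mathcal B_n|\le2n^3\exp\bigl(-\tfrac12(\ell')^{1-\eta}\bigr).
\]
The right side decays rapidly, because $(1+2\eta)(1-\eta)>1$. Thus $\E\sum_nn^P|\mathcal B_n|<\infty$ for every $P$, and almost surely $|\mathcal B_n|$ decays rapidly.

Let $\theta\notin\mathcal B_n$. Remove from $[0,n)$ a final interval of length less than $\ell'$, so that the remaining length is a multiple of $\ell'$. The removed interval has $\zeta\le C$. Divide the rest repeatedly into nearly equal parts, at multiples of $\ell'$, until all parts have length $\ell'$. Then divide these into parts of length $\ell$. The defects sum to at most $Cn(\ell')^{-\eta}$, so
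\begin{equation}\label{reduce}
\zeta_n(\theta)\le\sum_{0\le s<J}\zeta_\ell(\theta+s\ell\alpha)+o(n),\qquad J=q\lfloor n/\ell'\rfloor\sim n/\ell .
\end{equation}

We estimate the sum by equidistribution. By Lemma \ref{finite}, $\zeta_\ell$ differs by at most $C$ from the function
\[
F(\theta)=\log\Bigl(\max_{i,j\le C_1\ell}z_{ij}(G_{[0,\ell)})+e^{-\ell}\Bigr).
\]
By \eqref{kernel} and \eqref{H}, $F$ is H\"older continuous with norm at most $C(a)e^{C\ell}$. Its H\"older exponent is not random, and $C(a)$ is almost surely finite. We have $\dist(\nu\cdot\ell\alpha,\Z)\ge c(\ell|\nu|)^{-A}$. Approximating $F$ by a Fej\'er sum and summing geometric series, we obtain, uniformly in $\theta$,
\[
\Bigl|\frac1J\sum_{0\le s<J}F(\theta+s\ell\alpha)-\int F\,d\theta\Bigr|\le C(a)\,e^{C\ell}J^{-c}.
\]
Choose $c_0$ so small that the right side tends to zero. Then \eqref{reduce} and \eqref{good} give
\[
\zeta_n(\theta)\le J(\bar\zeta_\ell+C)+o(n)\le-4\gamma n+o(n).
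\]
For large $n$ this is at most $-3\gamma n$ for every $\theta\notin\mathcal B_n$.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}

\subsection{Decay of correlations}
We prove an estimate of all orders. Consider times $0=t_1\le\dots\le t_q$ whose largest gap is $\ell=t_{i+1}-t_i\ge2$. For observables $h_1,\dots,h_q$, let $\Cov^\theta_{\mathbf t}(h_1,\dots,h_q)$ be the covariance, with respect to $m$, of
\[
\prod_{j\le i}h_j\circ g_\theta^{t_j}\qquad\text{and}\qquad\prod_{j>i}h_j\circ g_\theta^{t_j}.
\]
If several gaps are largest, take the first.

\begin{prop}\label{multi}
Almost surely on the event \eqref{good} the following holds. For every $q\ge2$ there are sets $\mathcal B_{q,\ell}\subset\T^k$ whose measure decays rapidly in $\ell$. For every $\varrho$ there are $C,\gamma'>0$ such that
\[
|\Cov^\theta_{\mathbf t}(h_1,\dots,h_q)|\le Ce^{-\gamma'\ell}\prod_j\|h_j\|_{C^\varrho}
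\]
whenever $\mathbf t$ has largest gap $\ell$, $\theta\notin\mathcal B_{q,\ell}$ and $h_j\in C^\varrho$.
\end{prop}
\begin{proof}
Put $v=t_i$ and $w=t_{i+1}-1$. Since $g_\theta^{w+1}=f_{(w)}R_{(w)}G_{[v,w)}R_{(v)}g^v_\theta$, the covariance has the form
\[
\langle U_{R_{(w)}G_{[v,w)}R_{(v)}}\phi,\psi\rangle,\qquad\phi,\psi\in L^2_0(M),\quad\|\phi\|\,\|\psi\|\le\prod_j\|h_j\|_\infty .
\]
Here $\phi$ involves only the forcing at times before $v$, and $\psi$ only the forcing at times after $w$.

Let $(e_\mu)$ be a real orthonormal basis of $L^2(M)$ with $-\Delta e_\mu=\lambda_\mu e_\mu$. Fix $s$ with $\sum_\mu(1+\lambda_\mu)^{-s}\|e_\mu\|_\infty^2<\infty$, and set
\[
Y_{\mathbf t}(\theta)^2=\sum_{\mu_1,\dots,\mu_q}\ \prod_j(1+\lambda_{\mu_j})^{-s}\ \Cov^\theta_{\mathbf t}(e_{\mu_1},\dots,e_{\mu_q})^2 .
\]
By the Cauchy--Schwarz inequality, $|\Cov^\theta_{\mathbf t}(h_1,\dots,h_q)|\le Y_{\mathbf t}(\theta)\prod_j\|h_j\|_{H^s}$, with Sobolev norms on the right.

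Apply Lemma \ref{noise} with $n=q\ell$, and integrate first over $\xi_v$ and $\xi_w$. By \eqref{dens} and \eqref{g2},
\[
\E\bigl[Y_{\mathbf t}(\theta)^2e^{-\zeta([v,w))}\bigr]\le C_q\,\delta_{q\ell}^{-2p}.
\]
By \eqref{k1}, for large $\ell$ the event $Y_{\mathbf t}^2>\exp(\zeta([v,w))+\ell^{1-\eta})$ has probability at most $\exp(-\frac12\ell^{1-\eta})$. There are at most $(\ell+1)^q$ tuples with largest gap $\ell$. So, almost surely, the set of phases where this event occurs for some tuple has rapidly decaying measure.

Form $\mathcal B_{q,\ell}$ by adding to that set the phases where $\zeta_{\ell-1}(\theta+v\alpha)>-3\gamma(\ell-1)$ for some $0\le v\le q\ell$. By Proposition \ref{tail}, its measure decays rapidly too. Outside it, $Y_{\mathbf t}\le Ce^{-\gamma\ell}$.

Finally, let $\|h_j\|_{C^\varrho}\le1$. Mollifying at a scale $\epsilon$ changes $h_j$ by $O(\epsilon^\varrho)$ uniformly and gives it $H^s$ norm $O(\epsilon^{-s})$. The covariance is therefore at most $C\epsilon^\varrho+C\epsilon^{-qs}e^{-\gamma\ell}$. Take $\epsilon=e^{-\gamma\ell/(qs+\varrho)}$.
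\end{proof}

By the Borel--Cantelli lemma, almost every $\theta$ lies in only finitely many of the sets $\mathcal B_{2,\ell}$. This gives exponential decay of correlations. Integrating in $\theta$ gives the rest of statement (1).

\subsection{Lyapunov exponents}
By Proposition \ref{tail} and the Borel--Cantelli lemma, for almost every $\theta$ we have $\zeta_n(\theta)\le-3\gamma n$ for all large $n$. Lemma \ref{finite} then gives $\int\|Dg^n_\theta\|^{-d}\,dm\le Ce^{-3\gamma n}$. Hence
\[
m\bigl(\|Dg^n_\theta\|\le e^{2\gamma n/d}\bigr)\le Ce^{-\gamma n},
\]
and the top exponent is at least $2\gamma/d$ almost everywhere. This proves statement (2).

\subsection{The Central Limit Theorem}
We use the method of cumulants, as in \cite{BG}. Let $h\in C^\varrho$ have zero mean, and let $q\ge2$. The joint cumulant of $h\circ g_\theta^{t_1},\dots,h\circ g_\theta^{t_q}$ is a polynomial in the mixed moments. It vanishes if every moment is replaced by the product of its two parts, before and after the largest gap. The errors in these replacements are covariances as in Proposition \ref{multi}, with each $h_j$ equal to $h$ or to $1$.

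So the cumulant is $O(e^{-\gamma'\ell})$ outside $\mathcal B_{q,\ell}$, and it is bounded everywhere. Let $\Gamma_q(\theta)$ be the sum of the absolute values of these cumulants over all tuples $0=t_1\le\dots\le t_q$. It follows that $\Gamma_q$ is integrable. By the invariance of $m$, the $q$-th cumulant of $B_n^\theta h$ is at most
\[
q!\sum_{j<n}\Gamma_q(\theta+j\alpha)
\]
in absolute value. By the ergodic theorem this is $O(n)$ for almost every $\theta$.

Thus all cumulants of $n^{-1/2}B_n^\theta h$ of order at least three tend to zero. The variance is
\[
\frac1n\Var(B^\theta_nh)=\int h^2\,dm+\frac2n\sum_{j<n}\ \sum_{1\le\ell<n-j}\Cor_\ell^{\theta+j\alpha}(h,h).
\]
Truncate the inner sum at a fixed $\ell$, apply the ergodic theorem, and control the remainder by the integrability of $\Gamma_2$. This shows that the variance tends to $\sigma^2(h)$ for almost every $\theta$. Convergence of all cumulants to those of a normal law gives statement (3).

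\subsection{Large deviations}
The first cumulant of $B_n^\theta h$ vanishes and all others are $O(n)$. Hence $\int(B_n^\theta h)^{2q}\,dm=O(n^q)$ for every $q$. Markov's inequality gives $m(|B_n^\theta h|>tn)=O(n^{-q})$, which is statement (4). The proof of Theorem \ref{main} is complete.

\subsection{Proofs of the corollaries}
Choose the ample family by Lemma \ref{ample}, Hamiltonian or analytic as required. For Corollary \ref{exist}, take $f_\theta=f$, and take $\eps$ so small that $f\circ R_b\in\mathcal U$ for all $b\in Q$. For part (1), use case (G) with $k=1$, $\tau=\frac34$ and $\beta=\frac12$. For part (2), use case (G) with $k=2$, $\tau=\frac32$ and $\beta=1$. In both cases any large $L$ gives a set of admissible functions $a$ of positive probability.

For part (3), let $u_0$ be the given field and $F^t$ its flow from time $0$. Apply part (1) to $f=F^1$. Choose smooth functions $\chi_p,\dots,\chi_1$ of integral one, with disjoint supports placed in this order in $(0,1)$. For $t=n+s$ with $n\in\Z$ and $0\le s<1$, set
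\[
u(t,\cdot)=u_0(t,\cdot)+\sum_{i=1}^p\chi_i(s)\,b_i(\theta+n\alpha)\,F^s_*X_i .
\]
The flow of $u$ from time $n$ to time $n+1$ is $g_{\theta+n\alpha}$. The field $u$ is the restriction of a $C^\infty$ field on $\T^2\times M$ to the line $t\mapsto(t,\theta+t\alpha)$, and each derivative of $u-u_0$ in $(t,x)$ is $O(\eps)$. The flow over times less than one is uniformly Lipschitz. So for almost every $\theta$, exponential decay holds for all real times $t\ge0$.

For Corollary \ref{prev}, choose $2r<2\beta<\tau<k$ and use case (P). The law of the random cocycle $(R_{b(\theta)})$ is carried by $C^r$ cocycles and does not depend on $f$. Theorem \ref{main} says that it witnesses prevalence. As $\eps\to0$ this random cocycle tends to the identity in $C^r$ in probability, which gives density. \qed

\end{document}
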